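\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\SP}{\operatorname{sp}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\pr}{\operatorname{\mathit{pr}}}
\newcommand{\inc}{\operatorname{\mathit{in}}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\eps}{\varepsilon}

\title{Holes in $I^n$ beyond dimension $2^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quadratic forms, splitting patterns, Chow groups, Morava $K$-theory}

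\begin{document}

\begin{abstract}
Karpenko determined the dimensions and the splitting patterns of the
anisotropic quadratic forms in $I^n$ of dimension less than $2^{n+1}$.
We determine the splitting patterns of the forms in $I^n$ of dimension at most
$\max(64,2^{n+4})$, for every $n$ and in every characteristic $\ne2$.
The answer is a recursive condition whose first step is Karpenko's theorem.
The condition is necessary in all dimensions. We prove it sufficient for a
class of patterns of unbounded dimension.
The restrictions come from Morava $K$-theory of powers of quadrics.
The constructions use a modification of quadratic forms which preserves the
gap of the splitting pattern at a given power of $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All fields have characteristic $\ne2$. Quadratic forms are non-degenerate and,
except for auxiliary factors and subforms, even-dimensional.
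We write $I^n$ for the $n$-th power of the fundamental ideal of the Witt ring.
The \emph{splitting pattern} $\SP(\phi)$ of a form $\phi$ over $F$ is the set
of dimensions of the anisotropic parts of $\phi_E$, for all extensions $E/F$.

Karpenko \cite{K} proved that an anisotropic form in $I^n$ of dimension
$<2^{n+1}$ has dimension $2^{n+1}-2^i$, and deduced its splitting pattern.
Vishik showed that all even dimensions $\ge2^{n+1}$ occur \cite[thm.~7.1]{K}.
These results describe the union of the splitting patterns of the forms in
$I^n$. The individual patterns have many more holes, and those are our subject.
Let $\|x\|_r$ denote the distance from an integer $x$ to $2^{r+1}\Z$.

\begin{dfn}
Let $S$ be a finite set of non-negative even integers containing $0$.
For $a\ge1$ put
$$s_a=\max\{s\in S\mid s\le2^a\},\qquad m_a=2^a-s_a.$$
Suppose given sets $R_a\subset\{1,\dots,a-1\}$, whose elements are said to be
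\emph{released at stage} $a$. Define $k^a_r$, for $1\le r\le a$, by
$$k^a_a=s_a,\qquad
k^{a+1}_r=\begin{cases}k^a_r&\text{if }r\notin R_a,\\
2^r-m_a&\text{if }r\in R_a.\end{cases}$$
We call $S$ \emph{admissible} if the sets $R_a$ can be chosen as follows.
\begin{enumerate}
\item[(A1)] If $r\in R_a$, then $k^a_r<k^{a+1}_r$. Moreover, for the least
$b>r$ with $k^a_b\ne k^a_r$, one has $r+1,\dots,b-1\in R_a$ and
$$N^a_r:=2^a+2^b-2^r-k^a_r\in S.$$
\item[(A2)] An even $x\in(2^a,s_{a+1}]$ lies in $S$ if and only if, for every
$r\le a$, either $\|x\|_r\le k^a_r$, or else $r\in R_a$, $x\ge N^a_r$ and
$\|x\|_r\le k^{a+1}_r$.
\item[(A3)] If $r\in R_a$ and $m_a>0$, then after stage $a$ the indices $r$ and
$a$ are released at the same stages.
\end{enumerate}
A stage $a$ with $R_a\ne\emptyset$ and $m_a>0$ is called \emph{partial}.
\end{dfn}

Note that $\|s\|_r\le k^a_r$ for all $s\in S\cap[0,2^a]$. Taking $s=s_a$ gives
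\begin{equation}\label{ineq}
m_a\le k^a_r\quad\text{and}\quad m_a<2^r-k^a_r\qquad\text{for }r\in R_a.
\end{equation}

\begin{thm}\label{main}
Let $F_0$ be a field, $n\ge1$, and $S$ a set of integers not exceeding
$\max(64,2^{n+4})$. Then $S$ is the splitting pattern of a form in $I^n$ over
an extension of $F_0$ if and only if $S$ is admissible and does not meet
$(0,2^n)$.
\end{thm}

We deduce this from two statements with no bound on the dimension.

\begin{thm}\label{nec}
Every splitting pattern is admissible.
\end{thm}

\begin{thm}\label{suf}
Let $S$ be admissible. Assume that for every partial stage $a$:
\begin{enumerate}
\item[(B1)] if $r\in R_a$, no $j\ge r$ with $s_j=s_r$ is released before
stage $a$;
\item[(B2)] the least $a'>a$ with $R_{a'}\ne\emptyset$, if there is one,
satisfies $m_{a'}=0$ and $a\in R_{a'}$.
\end{enumerate}
Then $S$ is a splitting pattern over an extension of any given field.
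\end{thm}

\begin{example}\label{holes}
If $2^n$ is the least positive element of $S$, then $k^n_r=0$ for $r<n$, and
$N^n_r=2^{n+1}-2^r$. So (A2) leaves only the numbers $2^{n+1}-2^r$ below
$2^{n+1}$. This is Karpenko's theorem. Releasing all $r<n$ at stage $n$ and
taking $m_a=0$ from then on gives Vishik's theorem.

The set $\{0,4,8,12,14\}$ is not admissible. The set
$$\{0,2,14,16,18,30,34,38,42\}$$
is admissible, with $R_5=\{3\}$ and $m_5=2$, and Theorem \ref{suf} realizes it.
\end{example}

We expect every admissible set to be a splitting pattern, but we do not prove
this. It is all that is missing for a classification in all even dimensions.

Earlier restrictions on splitting patterns are in \cite{K1,K2,V2}, and lists in
low dimensions are in \cite{V1}. The summand of the Morava motive of a quadric
used here was introduced in \cite{GLPS} and studied by Lavrenov and Sechin
\cite{LS}. In characteristic $0$, Lemma \ref{vectors} and the last assertion of
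Lemma \ref{step} are theirs. Proposition \ref{divide} and Lemma \ref{twist}
follow their ideas of recovering Chow cycles by Vishik's symmetric operations
and of twisting by invertible motives. Morava $K$-theory is applied to the forms
in $I^n$ of dimension $<2^{n+1}$ in \cite{LSZ}. The idea of lifting a
correspondence to $X^3$ and composing the lift with itself comes from \cite{K}.

\section{Notation and preliminary observations}

We refer to \cite{EKM} for quadratic forms and Steenrod operations. We write
$\Ch$ for Chow groups modulo $2$.
Let $\Omega$ be the Brown--Peterson summand of $MGL^{2*,*}\otimes\Z_{(2)}$.
It is an oriented theory with coefficient ring
$\Lambda=\Z_{(2)}[v_1,v_2,\dots]$, where $\dim v_j=2^j-1$, and
$\Omega\otimes_\Lambda\Z_{(2)}$ is the $2$-local Chow theory
\cite{LM}, \cite[\S8]{Hoy}.
Hence lifts of generators of the Chow group generate $\Omega(Y)$. In particular,
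restriction to a generic fiber or to a perfect closure is surjective. We may thus
assume the base field perfect. By Gabber's theorem on alterations of odd degree
\cite{IT}, $\Omega(Y)$ is then generated by $1$ and by classes $[Z\to Y]$ with $Z$
smooth projective of dimension $<\dim Y$.

A class on a product $\bar Y$ of split quadrics is \emph{rational} if it comes
from $Y$. For the quadric $Y$ of a form of dimension $s$, let $h$ be the hyperplane
class and $H$ the span of its powers. For odd $y>0$, let $\ell_y$ be the class of a
linear subspace of dimension $(s-1-y)/2$, so that $h\ell_y=\ell_{y+2}$.
The $h^j$ with $j<s/2$ and the $\ell_y$ with $y<s$ form a basis of $\Omega(\bar Y)$.

Let $Y'$ be the quadric of a Witt-equivalent form of dimension $u\le s$. The
incidence correspondence and its transpose give rational maps
$\pr\colon\Omega(\bar Y)\to\Omega(\bar Y')$ and
$\inc\colon\Omega(\bar Y')\to\Omega(\bar Y)$. Both send $\ell_y$ to $\ell_y$, and
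$\pr(H)\subset H$. By Rost's decomposition (see \cite[\S2]{K}),
\begin{equation}\label{rost}
\Omega(Y^2)=(\inc\times\inc)\,\Omega(Y'^2)+\Omega(Y)\times\Omega(Y),
\end{equation}
the last term being the span of the external products.

The elements $s\in\SP(\phi)$ are called \emph{levels}. A class is \emph{rational at
level} $s$ if it is rational over the field of the generic splitting tower where
the anisotropic part of $\phi$ has dimension $s$. The quadric of this anisotropic
part is denoted $X_s$.

Fix a \emph{height} $a\ge2$, and put $P=2^a$ and $p=P-1$. Let $K$ be the theory
obtained from $\Omega$ by setting $2=0$, $v_a=1$ and $v_j=0$ for $j\ne a$. It is
graded modulo $p$. In this theory $[2](h)=h^P$, and $[\PP^j]=0$ for $j>0$.
Therefore, on the quadric of a form of dimension $s$, we have $\int\ell_y=1$ only
for $y=s-1$, and $\int h^j=1$ only for $j=s-1-P$.

Let $X$ be the quadric of a form Witt-equivalent to $\phi$ of dimension $2M$, with
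$M$ large and even. Then $\ell_1^2=0$. Put
$$e_y=\ell_y+h^{M-P+(y-1)/2}\qquad(y\text{ odd},\ 0<y<2P).$$
These classes are orthogonal to $H$, and $\int e_ye_{y'}=1$ exactly when
$y+y'=2P$. So $K(\bar X)=H\perp V$, where $V=V(\phi)$ has basis $e_y$. The
projector onto $V$ is rational, and $he_y=e_{y+2}$, with $e_y=0$ for $y>2P$.
The map $\pr$ shows that the choice of $M$ is immaterial.

Rational tensors in products of such spaces are stable under tensor products,
permutations, contractions, multiplication of a factor by $h$, and passage to
homogeneous components. We write $T(y,y',\dots)$ for the coefficients of $T$.
In a homogeneous tensor the sum of the indices is constant modulo $2p$.
A $2$-tensor $G$ is also an operator. It \emph{has the entry} $y\to y'$ if
$G(y',2P-y)\ne0$. Its transpose is written $G^t$.

\begin{lemma}\label{vectors}
At a level $s\le2P$, the rational classes on the quadric of any form
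Witt-equivalent to $\phi$ are spanned by the basis elements $h^j$ and the $\ell_y$
with $y>s$. The rational vectors in $V$ are spanned by the $e_y$ with $y>s$.
\end{lemma}

\begin{proof}
Otherwise, multiplying by a power of $h$ and applying $\pr$, we find that the class
of a point of $\bar X_s$ is rational. Over a purely transcendental extension,
embed $X_s$ in an anisotropic quadric $Y$ of dimension $2p$. By the grading, the
point class is a sum of generators of dimensions $0$, $p$, $2p$. The fundamental
class cannot occur, and closed points have even degree. So the point class is
$[Z\to Y]$ with $\dim Z=p$, and the class $z$ of $Z$ vanishes in $\Ch(\bar Y)$.

On varieties of dimension $p$ we have $\int[Z]\equiv\frac12\deg c_p(-T_Z)\pmod2$.
Indeed, both sides vanish on decomposable cobordism classes and are odd on a quadric.
Thus $\deg c_p(-T_Z)\equiv2\pmod4$. Since $c(T_Y)\equiv(1+h)^{2P}\equiv1\pmod2$ and
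all zero-cycles on $Y$ have even degree, the virtual normal bundle $N$ also has
$\deg c_p(N)\equiv2\pmod 4$. But $c_p(N)$ pushes forward to $\Sq^pz=z^2$ in $\Ch_0(Y)$,
and $4$ divides $\deg z^2$. This is a contradiction.
\end{proof}

In particular, at level $s$, fixing an index $y<2P-s$ of a rational tensor gives a
rational tensor, because it amounts to contraction with $e_{2P-y}$.

\begin{lemma}\label{step}
Let $\psi$ be anisotropic of dimension $s\ge4$. A tensor $T$ which is rational over
$F(\psi)$ has the form $T_0+\mu(e_{s-1})$, where $T_0$ and $\mu$ are rational over
$F$ and the first factor $V(\psi)$ of $\mu$ is contracted with $e_{s-1}$.
If $s>2P$, then $T$ is rational over $F$.
\end{lemma}

\begin{proof}
Spread $T$ out over the quadric of $\psi$. Then $T$ is recovered by pairing with
the point class $\ell_{s-1}$. Apply $\inc$, and write $\ell_{s-1}$ as the sum of
$e_{s-1}$ and an element of $H$.
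\end{proof}

\begin{lemma}\label{trace}
If an operator $G$ is rational at a level $u\le P$, then its diagonal entries at
the $y\notin(u,2P-u)$ add up to $0$.
\end{lemma}

\begin{proof}
Assume $u>0$. The trace of $\pr\circ G\circ\inc$ on $K(\bar X_u)$ is the integral
of a rational class. It vanishes by Lemma \ref{vectors}. This operator preserves the
Lagrangian subspace $H$. Its traces on the quotient and on $H$ are the sums of the
diagonal entries at $y<u$ of $G$ and of $G^t$, respectively.
\end{proof}

Let $Y,Y'$ be quadrics of anisotropic forms $\phi,\phi'$ of dimension $s$.
A rational cycle $\xi\in\Ch(\bar Y\times\bar Y')$ maps $H$ to $H$. We say that it
has the entry $y\to y'$ if $\ell_{y'}$ occurs in $\xi_*\ell_y$.
For $y>y'$, this means that $\xi$ contains $h^{(s-1-y)/2}\times\ell_{y'}$.

\begin{lemma}\label{lift}
If $\xi$ has dimension $s-2+g$, there is a rational operator $V(\phi)\to V(\phi')$
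with the same entries $y\to y-2g$, for all $y<\min(s,2P)$ such that $e_{y-2g}$ is
not rational. The transposes are related in the same way.
\end{lemma}

\begin{proof}
Lift $\xi$ to a class $z$ in $K$, and project $\inc\circ z\circ\pr$ to $V(\phi')$.
The elements of $H$ contribute only rational vectors to the image of $e_y$.
\end{proof}

\section{Strategy of proof}

For an operator $G$ on $V$, let $C(G)$ be the set of even $w$ such that $G$ has the
entry $w+1\to w-1$. Note that $C(G^t)=2P-C(G)$.

\begin{dfn}
An even $w\in[0,2P]$ is a \emph{wall} at level $s$ if it lies in $C(G)$ for no $G$
rational at this level. The walls of $\phi$ are the walls at the top level.
\end{dfn}

For even $u<u'$, the interval $(u,u')$ is free of walls if and only if some rational
operator has the entry $u'-1\to u+1$. In one direction, compose with powers of $h$.
In the other, multiply homogeneous operators which lower indices by $2$.

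At a level $s\le2P$, all levels $\le s$ are walls, by Lemma \ref{vectors}. If $s'$ is the
preceding level, then $(s',s)$ is free of walls, by Lemma \ref{step} applied to
$e_{s'+1}$. So the walls determine the splitting pattern.

As the level increases, new walls may appear. In \S\ref{X2} and \S\ref{X3} we prepare
a lower and an upper bound for the level at which this happens. In \S\ref{proof} both
bounds turn out to be $N^a_r$. In \S\ref{exist} we construct forms with prescribed walls.

\section{Cycles on $X^2$}\label{X2}

Let $\St\colon\Omega(Y)\to\Omega(Y)((t))$ be Quillen's multiplicative Steenrod
operation \cite[\S3]{V4}. It is induced by the operation on $MGL$ which sends $c_1(L)$ to
$c_1(L)c_1(L\otimes L_0)$, where $t=c_1(L_0)$. It doubles codimension. On $\Ch^d$ it
reduces to $\sum t^{d-n}\Sq^n$. It preserves the ideal
$\fa=(2,v_1,\dots,v_{a-1})$, and $\St(v_a)\equiv t^{-p}v_a\pmod\fa$.
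Put $\langle2\rangle=[2](t)/t$.

\begin{lemma}
For smooth projective $Y$ and $z\in\Omega(Y)$, one has
$$\St(z)\in\Omega(Y)[[t]]+\langle2\rangle\,\Omega(Y)((t)).$$
\end{lemma}

\begin{proof}
In characteristic $0$ this is part of \cite[thm.~7.1]{V3}. Quillen's argument
\cite{Q} applies in general. It suffices to treat a class $[Z\to Y]$ in $MGL$.
Embed $Z$ in $Y\times\PP^n$, and use the Borel $\mu_2$-equivariant theory, whose
value on $Y$ is obtained by adjoining $t$ with $[2](t)=0$.

Let $x$ be the pull-back of $[Z\times Z]$ to $Y\times\PP^n\times\PP^n$. By the excess
intersection formula, its restriction to the fixed locus $Y\times\PP^n$ is $\St[Z]$.
The action on the complement is free. So, after inverting $t$, the class $x$ is the
push-forward of $\St[Z]/c_n(T_{\PP^n}\otimes L_0)$. By Riemann--Roch, the
push-forward of $x$ to $Y$, which is a power series, equals $\St(z)$ modulo
$\langle2\rangle$.
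\end{proof}

For a class $z$ on a product of split quadrics, let $\Phi(z)$ be the polar part of
$\St(z)/\langle2\rangle$. The map $\Phi$ is additive. By the lemma, $\Phi(z)$ has
integral coefficients, and these are rational if $z$ is.

\begin{prop}\label{divide}
Let $u\le s$ be levels and $i\ge2$, with $u\le2P$ and $u-2i<P$. Put $d=s-1-i$.
Let $G$ be rational at level $s$. Let $\xi\in\Ch^d(\bar X_s^2)$ be the sum of the terms
corresponding to the entries $y\to y-2i+2$ of $G$ with $y<u$, and of the transposed
terms corresponding to those of $G^t$.

If $n\ge0$ and $d-2p<n<p$, then some cycle rational at level $s$ agrees with
$\Sq^n\xi$ in all terms involving an $\ell_y$ with $y<u$.
\end{prop}

\begin{proof}
Assume $G$ homogeneous and write $v=v_a$. The class $\pr\circ G\circ\inc$ is the image
of $z_0+z_1+z_2$, with $z_\nu\in\Omega^{d-\nu p}(\bar X_s^2)$ rational, plus classes of
codimension $>d$.

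Let $\fJ\subset\Omega(\bar X_s^2)$ be spanned by the external products of classes
rational at level $u$. By multiplicativity, $\fJ$ is stable under $\St$ and $\Phi$.
Its images in $K$ and in $\Ch$ involve no $\ell_y$ with $y<u$.

By \eqref{rost}, $z_\nu$ is congruent modulo $\fJ$ to a sum of terms $gb$. Here
$g\in\Lambda$, and $b$ is the image of a basis element of $\bar X_u^2$ involving some
$\ell_y$. Such a basis element has codimension $\ge u/2-1$, so
$$\dim g\ge\nu p+i-u/2>\nu p/2\qquad\text{for }\nu=1,2.$$
Let $\xi_\nu$ be the sum of those $b$ of codimension $d$ for which
$g\equiv v^\nu\pmod\fa$. Then $\xi=\xi_0+\xi_1+\xi_2$.

Write $\St(g)=g_++\langle2\rangle\Phi(g)$ with $g_+\in\Lambda[[t]]$. Then $\Phi(gb)$ is
the polar part of $\Phi(g)\St(b)+g_+\Phi(b)$. Reduce the coefficients to $\F_2[v]$,
where $\langle2\rangle=vt^p$, and let $\nu\ge1$. The coefficients of $g_+$ have dimension
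$\ge2\dim g>\nu p$, so $g_+\equiv0\pmod{v^{\nu+1}}$. Hence, modulo $v^\nu$,
$$\Phi(g)\equiv0\ \text{ if }g\in\fa,\qquad
\Phi(g)\equiv v^{\nu-1}t^{-(\nu+1)p}\ \text{ if }g\equiv v^\nu\ (\mathrm{mod}\ \fa).$$
Also, $g\in\fa$ whenever $\dim g\le2p$ is not a multiple of $p$. Finally, $\St(b)$ and
$\Phi(b)$ involve no basis elements of smaller codimension than $b$.

Since $d<3p$, the coefficient of $t^{d-3p}$ in $\Phi(z_2)$ is a rational class of
codimension $d-p$. By the above formulas, its terms of codimension $d$ modulo $\fJ$
reduce to $v\xi_2$. Adding this class to $z_1$, we may assume $\xi_2=0$.

Since $d-n-2p<0$ and $n<p$, the coefficient of $t^{d-n-2p}$ in $\Phi(z_1)$ reduces to
$\Sq^n\xi_1$ modulo $\fJ$. It remains to add $\Sq^nz_0$.
\end{proof}

Taking $u=s$ and $n=0$ gives a converse to Lemma \ref{lift}.

\begin{cor}\label{chow}
At a level $s\le P$, for any $g\ge1$, the entries $y\to y-2g$ with $y<s$ of a
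rational operator and of its transpose are those of a rational cycle on $X_s^2$
and of its transpose.\qed
\end{cor}

\begin{cor}\label{class}
Let $u<u'\le s$ be consecutive walls at a level $s\le P$, with $u'-u\ge4$.
There is $g\ge0$ such that $u+g$ and $u'+g$ are consecutive levels $\le s$, and
$w\in C(G)\Leftrightarrow w+g\in C(G)$ for all rational $G$ and all $w\in(u,u')$.
\end{cor}

\begin{proof}
We use \cite[prop.~4.5 and thm.~4.24]{K}. The minimal rational cycles on $X_s^2$ of
dimension $\ge s-2$ are disjoint, and they span the essential rational cycles.
They are the derivatives, that is, the multiples by $h^i\times h^j$, of the
primordial cycles. The highest entry of a primordial cycle is $s''-1\to s'+1$, for
consecutive levels $s'<s''$.

By Corollary \ref{chow}, some minimal cycle has the entry $u'-1\to u+1$. It is
primordial, since a longer entry would cross a wall. Its highest entry defines $g$,
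and the minimality of its derivatives gives the equivalence.
\end{proof}

\section{Cycles on $X^3$}\label{X3}

Let $s_a$ be the largest level $\le P$. Let $s'<s$ be consecutive levels with
$P<s\le2P$. A \emph{test tensor} is a $2$-tensor $\Theta$, rational at level $s$,
with $\Theta(y,y')=0$ for $y+y'<2s-2$.

\begin{prop}\label{contract}
Let $u$ be a level and let $u'\in(u,s_a]$ be even. Assume that $(u,u')$ contains a wall at
level $s$, but none at level $s'$. Then $s+u\le2P$, and there are $\lambda_j\in\F_2$,
indexed by the even $j\in[0,2P-s-u]$, with $\lambda_0=1$ and the following properties.
\begin{enumerate}
\item $\sum_j\lambda_j\,\Theta(s-1-j,\,s-1+j)=0$ for every test tensor $\Theta$.
\item If $j>0$ and $\lambda_j\ne0$, then $u'$ is not a wall at any level $<s-j$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\alpha=u+1$, $\beta=2P-u'+1$ and $c=2P-s+1$. Some operator rational at level $s'$
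has a non-zero coefficient at $(\alpha,\beta)$, and none does at level $s$. By Lemma
\ref{step}, there is a homogeneous $3$-tensor $\mu$, rational at level $s$, with
$\mu(c,\alpha,\beta)=1$. The vector $\mu(\cdot,\alpha,\beta)$ is rational at level $u$.
Hence $c>u$, that is, $s+u\le2P$.

Contract two copies of $\mu$ with $\Theta$ and with each other, inserting a power of
$h$. We get an operator, rational at level $s$, whose coefficient at $(\alpha,\beta)$
must vanish:
\begin{equation}\label{sum}
\sum_{x,x'}\ \sum_{\gamma+\gamma'=\alpha+\beta}
\Theta(2P-x,2P-x')\,\mu(x,\alpha,\gamma)\,\mu(x',\gamma',\beta)=0.
\end{equation}

Consider a non-zero term. We have $x+x'\le2c$. By homogeneity,
$x'+\gamma'\ge c+\alpha$, because $c+\alpha\le2p$. We also have $x+\gamma\ge c+\beta$.
Otherwise $x+\gamma\le c+\beta-2p\le P$. Then the vector $\mu(x,\cdot,\gamma)$ would be
rational at level $s_a$ and would involve $e_\alpha$, against Lemma \ref{vectors}.
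Adding up, we see that all three inequalities are equalities. So, for an even $j$,
$$x=c+j,\qquad x'=c-j,\qquad\gamma=\beta-j,\qquad\gamma'=\alpha+j.$$

The sum \eqref{sum} is also the trace of a product of four operators: $\Theta$,
$\mu(\cdot,\alpha,\cdot)$, a power of $h$, and $\mu(\cdot,\cdot,\beta)$, suitably
transposed. Each is rational at level $u$. So each preserves the spans of the $e_y$
with $y>u$ and with $y>2P-u$. By Lemma \ref{trace}, the trace may be computed on the
quotient of these two spans. This keeps only the terms with all indices in
$(u,2P-u)$, for which $0\le j\le2P-s-u$.

For these terms put
$\lambda_j=\mu(c+j,\alpha,\beta-j)\,\mu(c-j,\alpha+j,\beta)$, and put $\lambda_j=0$
otherwise. This gives (1). If $\lambda_j\ne0$, the operator $\mu(c+j,\cdot,\cdot)$ has the
entry $u'-1+j\to u+1$. It is rational at all levels $<s-j$, which gives (2).
\end{proof}

\begin{cor}\label{shift}
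Some $\lambda_j$ with $j>0$ is non-zero. If there is only one such $j$, then
\begin{equation}\label{rel}
\Theta(s-1,s-1)=\Theta(s-1-j,s-1+j)
\end{equation}
for all test tensors. In that case, for $G$ rational at level $s$ and
$|w-P|\le s-P$, one has $w\in C(G)\Leftrightarrow w-j\in C(G)$.
\end{cor}

\begin{proof}
For the first assertion take $\Theta=h^{s-1-P}$. For the last, take the homogeneous
component of $G$ with index sums $\equiv2P-2$. Multiply its two factors by the powers of
$h$ which move $(w-1,2P-w-1)$ to $(s-1,s-1)$. The result is a test tensor.
\end{proof}

\section{Proof of Theorem \ref{nec}}\label{proof}

Let $S=\SP(\phi)$. A \emph{frame} is a sequence of even integers
$0\le k_1\le\dots\le k_a$ with $k_r\le2^r$ and $\|k_j\|_r\le k_r$ for $r<j$. Thus
\begin{equation}\label{dich}
k_j=k_r\quad\text{or}\quad k_j\ge2^{r+1}-k_r\qquad(r<j).
\end{equation}
Put $J_r=(k_r,2^{r+1}-k_r)$. The \emph{type} of an even $w\in[0,2P]$ is the largest
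$r$ with $\|w\|_r>k_r$, or $0$ if there is none. For $w$ of type $r$, let $\bar w$ be its
least non-negative residue modulo $2^{r+1}$. So $\bar w=0$ if $r=0$, and
$\bar w\in J_r$ otherwise. If $0<r<a$, then $k_r<k_{r+1}$, whence
$J_r\subset(0,k_{r+1})$.

A frame \emph{describes} a level at height $a$ if, at this level,
\begin{enumerate}
\item[(F1)] $w\in C(G)\Leftrightarrow\bar w\in C(G)$ for all $w$ and all rational $G$;
\item[(F2)] the intervals $J_r$ are free of walls.
\end{enumerate}
The walls are then exactly the numbers of type $0$.

\begin{prop}\label{frames}
There are sets $R_a$ satisfying {\rm(A1)} with the following property.
Let $a\ge2$ and let $s\in[s_a,s_{a+1}]$ be a level. In $(k^a_1,\dots,k^a_a)$, replace
$k^a_r$ by $k^{a+1}_r$ for all $r\in R_a$ with $N^a_r\le s$. The result is a frame
which describes $s$ at height $a$.
\end{prop}

\begin{proof}
We use induction on $a$. For $a\ge3$, all levels $\ge s_a$ are described at height
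$a-1$ by $(k^a_1,\dots,k^a_{a-1})$, by Lemma \ref{step}. Since $s_a$ is a wall there,
$(k^a_1,\dots,k^a_a)$ is a frame. For $a=2$ it is a frame as well.
If $k^a_r<\min(2^r,s_a)$, define $b$ and $N_r=N^a_r$ as in (A1).

\medskip\noindent{\bf Step 1.} \emph{The interval $J_a$ is free of walls at all levels
in $[s_a,s_{a+1}]$.}

Let $u=s_a<P$. At level $u$, use the operator $e_{u+1}\otimes e_{u+1}$. If the next level
$s$ is $\le2P$, then $u$ and $s$ are consecutive walls at level $s$. Walls are symmetric
about $P$, so $s=2P-u$. For larger levels $s$, apply Lemma \ref{step}.
The coefficient $\mu(2P-s+1,u+1,u+1)$ vanishes, since $\mu(\cdot,u+1,u+1)$ is rational at
level $u>2P-s+1$.

\medskip\noindent{\bf Step 2.} \emph{Let $a\ge3$ and $k=k^a_r<\min(2^r,s_a)$. Then
$(k,2^{r+1}-k)$ is free of walls at the levels $s\in[s_a,N_r)$.}

At height $a-1$, the number $k$ is a wall, and a rational operator has the entry
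$2^b-k-1\to k+1$. Apply Proposition \ref{divide} at that height, with $i=2^{b-1}-k$.
Take $u=s_{a-1}$ if $b<a$. If $b=a$, take $u=2^a-k$, which is a level by Step 1 for $a-1$.
In both cases $u\ge2^b-k$ and $u-2i<2^{a-1}$.

The cycle $\xi$ contains $h^x\times\ell_{k+1}$, where $x=(s-2^b+k)/2$.
Put $x_0=(s-2^a+k)/2$. Then
$$x\equiv x_0\pmod{2^{b-1}},\qquad x_0<2^{b-1}-2^{r-1}.$$
Let $n$ be the largest multiple of $2^r$ not exceeding $\max(x_0,0)$. Then
$\binom xn$ is odd and
$$2x_0+1-2^{b-1}<n\le2^{b-1}-2^r.$$
The left side is the number $d-2p$ of Proposition \ref{divide}, so this $n$ is allowed.

The term $h^{x+n}\times\ell_{k+1}$ occurs in $\Sq^n\xi$. Indeed, any other contribution
would come from a term $h^{x+g}\times\ell_{k+1-2g}$ with $0<g\le n$, whose entry would cross the
wall $k$. We obtain a rational cycle with the entry $2^b-k-1-2n\to k+1$, and
$2^b-2n\ge2^{r+1}$. Now apply Lemma \ref{lift} at height $a$.

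\medskip\noindent{\bf Step 3.} \emph{The frame $(k^a_r)$ describes the level $s_a$.}

For $a=2$, the only case to check is $S\cap[0,4]=\{0,4\}$. There we need
$2\in C(G)\Leftrightarrow2\in C(G^t)$. This follows from Corollary \ref{chow} and the
symmetry of primordial cycles \cite[thm.~4.24]{K}.

For $a\ge3$, Steps 1 and 2 give (F2). By Corollary \ref{chow} and Lemma \ref{lift}, a
rational $G$ yields a rational $G'$ at height $a-1$ such that $C(G)$ agrees with $C(G')$, and
$C(G^t)$ with $C(G'^t)$, below $s_a$. Hence $w\in C(G)\Leftrightarrow w-P\in C(G')$ for
$w>2P-s_a$. Now (F1) follows from (F1) at height $a-1$.

\medskip\noindent{\bf Step 4.} Let $s'<s\le2P$ be consecutive levels, $s'\ge s_a$, and assume
that $s'$ is described as claimed. We release $r$ at level $s$ if the current interval $J_r$
contains a wall at level $s$. \emph{We claim that then $r$ has not yet been released at
this stage, that $s=N_r$, and that, with $k=k^a_r$,}
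\begin{equation}\label{star}
2^r+\eps\in C(G)\Leftrightarrow P+\eps\in C(G)\qquad(|\eps|<2^r-k)
\end{equation}
\emph{for all $G$ rational at level $s$.}

For an index already released, \eqref{star} and Step 1 show that $J_r$ is free of walls.
Step 1 also excludes $k=s_a$. So $N_r$ is defined, and $s\ge N_r$ by Step 2. For $a=2$
this inequality is trivial, since $N_1=6$.

Suppose first that $r=b-1$. The ends of $J_r$ are consecutive walls at level $s_a$.
Corollary \ref{class} translates $J_r$ to an interval $(u,u')$ between two levels.
Apply Proposition \ref{contract} to this interval. Since $u'$ is a wall at level $u'$, a
positive $j$ with $\lambda_j\ne0$ satisfies
$$s-u'\le j\le2P-s-u.$$
Thus $s\le P+(u'-u)/2=N_r$. So $s=N_r$ and $j=P-(u+u')/2$.
Corollary \ref{shift} gives \eqref{star}.

Since $P+m_a\le s$ and $\|m_a\|_r\le k$, we also get $m_a\le k$. Therefore
$P-2^b+k$ and $P-k$ are consecutive walls at level $s_a$. If $k<2^{b-2}$, they are
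consecutive levels, by Corollary \ref{class}: there is no room for a translate above them.
In that case we may take them as $u,u'$, and $j=2^r$.

Now let $r<b-1$, so that $k<2^r\le2^{b-2}$. The initial interval $J_{r+1}$ contains $J_r$.
By descending induction on $r$, the indices $b-1,\dots,r+1$ have been released, the last
one at level $N_{r+1}=N_r-2^r$. Put
$$u=P-2^b+k,\qquad u'=u+2(2^r-k).$$
We have just seen that $u$ is a level. In the frames describing the levels from $N_{r+1}$
to $s'$, we have $k_j\ge2^j-k$ for $r<j<b$, and $k_j\ge2^b-k$ for $j\ge b$. So $u'$ has
type $0$. The even numbers in $(u,u')$ have type $r$, as do those at distance
$<2^r-k$ from $P-2^r$.

By (F1), Proposition \ref{contract} applies to $(u,u')$. Since $u'$ is a wall at level
$N_{r+1}$, a positive $j$ with $\lambda_j\ne0$ satisfies
$$2^r+(s-N_r)=s-N_{r+1}\le j\le2P-s-u=2^r-(s-N_r).$$
So $s=N_r$ and $j=2^r$. Corollary \ref{shift} and (F1) give \eqref{star}.

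\medskip\noindent{\bf Step 5.} \emph{The new frame describes the level $s$.}

Since $J_r$ contains a wall and $J_a$ does not, \eqref{star} gives $m_a<2^r-k$.
This completes (A1). Replacing $k$ by $2^r-m_a$ gives a frame, by \eqref{dich} and because
$2^r-m_a\equiv s_a\pmod{2^r}$. The new $J_r$ is free of walls, by \eqref{star}.

We check (F1), treating the released indices one at a time. It suffices to consider
$w=2^r+\eps$ with $m_a\le|\eps|<2^r-k$. Note that $P+\eps$ has old type $\le r$.
If $|\eps|\le k$, the old residue of $P+\eps$ is the new residue of $w$.
If $|\eps|>k$, then $k<2^{r-1}$, so $k_{r-1}=k$ and $w$ has new type $r-1$.
For $\eps<0$, its new residue is $w$ itself. For $\eps>0$, it is $\eps$, which is the old
residue of $P+\eps$. In all cases, \eqref{star} gives (F1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{nec}]
A level $s$ is a wall at level $s$. An even number between consecutive levels $s'<s$ is
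not a wall at level $s$, hence not at level $s'$. So Proposition \ref{frames} gives (A2).

Let $r\in R_a$ and $m_a>0$. By Lemma \ref{lift}, the relation \eqref{star} for
$|\eps|<m_a$ holds for the rational cycles at level $s_{a+1}$. By Corollary \ref{chow},
it holds at all greater heights, for all levels $\ge s_{a+1}$. So $J_r$ and $J_a$ acquire
walls simultaneously and keep equal lengths. This is (A3).
\end{proof}

We write $s_a(\phi)$, $k^a_r(\phi)$ and $R_a(\phi)$ for the data just constructed. Note that
$k^{a+1}_r(\phi)$, for $r\le a$, is the maximum of $\|w\|_r$ over the walls of $\phi$ at
height $a$.

\section{Possible splitting patterns}\label{exist}

A \emph{family} is a quadratic bundle over a smooth connected variety. Its \emph{members}
are the fibers at field-valued points. Every level of a member is a level of the
generic member. An operator rational for the generic member is rational for every
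member: extend the class over the base and restrict it. Its coefficients do not change,
because the quadric bundle becomes cellular over a smooth cover of the base.

Consider finitely many equations in the Witt ring, whose unknowns are the entries of
diagonal forms. Their solutions, over all field extensions, are the members of one
family. To build it, start from the torus of the unknowns. For each equation, pass to a
connected component of the scheme of Lagrangians of the difference of its two sides.
Every solution lifts, since a hyperbolic form has rational Lagrangians in both rulings.

Congruences modulo $I^a$, divisibility by a Pfister form, bounds on dimension and subform
relations can all be written as such equations. We always take enough unknowns to
accommodate the finitely many solutions under consideration.

\begin{lemma}\label{twist}
At height $a$, the rational operators $V(q_1)\to V(q_2)$ do not change when the same
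element $\sigma\in I^{a+1}$ is added to $q_1$ and $q_2$.
\end{lemma}

\begin{proof}
By additivity and specialization, it suffices to show that a rational $G$ stays rational
when $\sigma=t_0\pf{t_1,\dots,t_{a+1}}$, with independent variables $t_j$.
The identity $V(q_j)\to V(q_j+\sigma)$ is rational over the function field of $\sigma$.
By Lemma \ref{step} it equals $T_j+\mu_j(e)$, where $e=e_{2P-1}\in V(\sigma)$.

Over $\bar F(t_0,\dots,t_{a+1})$, all vectors of the source are rational, and no non-zero
vector of the target is. So $T_j=0$. The tensor $e\otimes e$ is rational, being the
operator $h^p$. Hence $\mu_2(e)\circ G\circ\mu_1(e)^t$ is rational.
\end{proof}

\begin{lemma}\label{compare}
Let $q=\rho+\psi$ with $\dim\psi=k<2^r$. Assume $r\in R_a(\rho)$ and $k^a_r(\rho)=0$.
Then every rational operator $G$ on $V(q)$ at height $a$ satisfies
$$w\in C(G)\Leftrightarrow w-2^r\in C(G)\qquad(|w-P|<2^r-k).$$
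\end{lemma}

\begin{proof}
The inclusion of a subquadric, followed by $\pr$, gives a rational map $V(q)\to V(\rho)$
with $e_y\mapsto e_{y+k}$. By Step 4 above, \eqref{rel} holds for $\rho$ with $j=2^r$, at a
level $s\ge P+2^r$. Apply the map to both factors of $G$, and argue as in
Corollary \ref{shift}.
\end{proof}

Here is the main construction.

\begin{dfn}
Let $j<a$, and let $q\in\psi+\pi I+I^a$, where $\pi$ is a $j$-fold Pfister form and
$\dim\psi=k\le2^j$. Suppose that $\psi$ is a subform of $c\pi\pf x$ for some scalars $c,x$.
The Witt class
$$q'=q-\pf x(\psi-c\pi)$$
is a \emph{mutation} of $q$, of \emph{index} $j$ and \emph{size} $k$.
The trivial mutation, with $x=1$, is always available.
\end{dfn}

\begin{prop}\label{mutate}
Let $a\ge3$, and let $i\le k$ be even and positive. If $s_a(q')\le2^a-i$, then
$s_a(q)\le2^a-i$.
\end{prop}

\begin{proof}
Put $\zeta=\psi\perp-c\pi$. Up to a common summand from $I^a$, the two classes are
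$$q_0=\zeta\perp\pi\beta,\qquad q_0'=x\zeta\perp\pi\beta,$$
with $\dim\beta$ odd. Adding hyperbolic planes to $\beta$, we make their dimension
$2^m+k$, with $m$ large. We claim that at height $a-1$ some rational operator
$V(q_0)\to V(q_0')$ has the entry $i-1\to i-1$.

By specialization, we may assume that $\pi,c,x,\beta$ and the subform
$\psi\subset c\pi\pf x$ are generic. Then $q_0$ and $q_0'$ are anisotropic, as one sees
by specializing to $\psi\subset-cx\pi$. They have the level $2^m$: take $x=1$ and $\psi$
hyperbolic. They have all even levels $\le k$: take $\pi$ hyperbolic.

Write $D(\cdot)$ for the set of non-zero values over an arbitrary extension. We show that
\begin{equation}\label{values}
xD(\zeta)\subset D(\zeta)D(\pi).
\end{equation}
We may scale so that $c=1$. A value $z$ of $\zeta$ is a value of
$\langle w\rangle\perp-\pi$ for some $w\in D(\psi)$. Since $w\in D(\pi\pf x)$, the form
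$\pi\pf{x,w}$ is hyperbolic. So $x$ is a similarity factor of $\pi\pf w$. Therefore
$xz=wz_1-z_2$ with $z_1,z_2\in D(\pi)\cup\{0\}$. If $z_1=0$, then $xz\in D(\zeta)$.
Otherwise $xz=z_1(w-z_2/z_1)$. This proves \eqref{values}.

The set $D(\pi\beta)$ is stable under $D(\pi)$. So, by \eqref{values}, $q_0$ and $q_0'$ are
isotropic over the same extensions. There are thus rational maps between their quadrics
in both directions. Let $\delta$ be the composite of their graphs, a correspondence on
the quadric of $q_0$. Write $\delta_y\in\F_2$ for its entry $y\to y$. Then
$\delta_{2^m+k-1}=1$.

By Vishik's theorem on excellent connections \cite{V2}, we have
$\delta_y=\delta^t_{2^l-y}$ whenever some level $\le2^l$ exceeds both $y$ and $2^l-y$. Hence
$$1=\delta_{2^m+k-1}=\delta^t_{2^m-k+1}=\delta_{k-1}.$$
Moreover, $\delta_y=\delta_y^t$ if $y\pm1$ are levels \cite[lemma 4.19]{K}. So
$\delta_y=\delta_{2^l-y}$ for $2^{l-1}<y<\min(2^l,k)$. By induction, all $\delta_y$ with
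$y<k$ equal $\delta_1$. Thus $\delta_{i-1}=1$, and the first graph has the entry
$i-1\to i-1$. The claim follows by Lemma \ref{lift}.

Now use Lemma \ref{twist} and transpose. We get a rational operator $V(q')\to V(q)$ with
the entry $y\to y$, where $y=2^a-i+1$. By Lemmas \ref{vectors} and \ref{step}, the vector
$e_y$ is rational for $q'$. Its image involves $e_y$, so $y>s_a(q)$.
\end{proof}

The next lemma is Hoffmann's construction \cite{Hof}, applied to several forms at once.

\begin{lemma}\label{embed}
Given finitely many anisotropic forms over $E$ of dimension $\le2^{r-1}$, there are an
extension $E'$ and an anisotropic $r$-fold Pfister form $\tau$ over $E'$ containing each of
them, such that $E'(\tau)/E$ is purely transcendental.
\end{lemma}

\begin{proof}
Start with the generic $\tau$. As long as one of the given forms $\eta$ is not a subform,
adjoin the function field of the anisotropic part $\zeta$ of $\tau\perp-\eta$.
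We have $\dim\zeta>2^r-\dim\eta\ge\dim\eta$. So $\zeta$ is isotropic over $E'(\tau)$, and pure
transcendence persists.

If $\tau$ became isotropic, $\zeta$ would be similar to a subform of $\tau$ with complement
of dimension $<\dim\eta$. Then $\eta$ would be isotropic over $E'(\tau)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{suf}]
Call an index $j$ \emph{simple} if $m_j>0$ and $R_j=\emptyset$. Say that $q$ satisfies $(C_j)$
if $q\in\psi+\pi I$, with $\dim\psi=s_j$ and $\pi$ a $j$-fold Pfister form. The anisotropic
forms in $\pi I$ have dimension divisible by $2^{j+1}$. So $(C_j)$ implies
$\|s\|_j\le s_j$ for all $s\in\SP(q)$.

We construct anisotropic forms $\phi_a$ with the following properties.
\begin{itemize}
\item $\SP(\phi_a)=S\cap[0,2^a]$, and $R_j(\phi_a)=R_j$ for $j<a$.
\item For simple $j<a$, the form $\phi_a$ is congruent modulo $I^{j+1}$ to a form of
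dimension $s_j$. It satisfies $(C_j)$ if $j$ is not released before stage $a$.
\end{itemize}
Any anisotropic form of dimension $s_1$ serves as $\phi_1$. Given $\phi_a$, let $\phi$ be the
generic solution $q$ of the following conditions.
\begin{enumerate}
\item[(i)] $q\equiv\phi_a$ modulo $I^a$, and modulo $I^{a+1}$ if $R_a=\emptyset$.
\item[(ii)] $(C_j)$ holds for the simple $j\le a$ not released at any stage $\le a$.
\item[(iii)] If stage $a$ is partial, let $j_1<j_2<\dots$ be the numbers $b-1$ attached to the
$r\in R_a$. Successive mutations of $q$, of indices $j_1,j_2,\dots$ and sizes
$s_{j_1},s_{j_2},\dots$, lead to a class congruent modulo $I^{a+1}$ to a form of dimension $s_a$.
\end{enumerate}
By (B2) and (A3), the indices released at a partial stage are simple and have not been
released before. So $q=\phi_a$ is a solution, with trivial mutations. So is an anisotropic
$(a+1)$-fold Pfister form over a field splitting $\phi_a$.

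\medskip\noindent{\bf A solution for each simple $r\in R_a$.}
Put $k=s_r$, and let $f\le a$ be minimal with $s_f>k$. The indices $r,\dots,f-1$ are simple by
\eqref{ineq}. By (A1), each of them is released at some stage $\le a$. The level of $\phi_a$
which follows $k$ is $2^f-k$. Let $E$ be the corresponding field.

Over $E$ we have $\phi_a=\psi-\Pi$, with $\dim\psi=k$ and $\Pi\in I^f$ non-zero of dimension
$\le2^f$. By the Arason--Pfister theorem, $\Pi=c\pi\pf x$ with $\pi$ an $(f-1)$-fold Pfister
form. Comparing dimensions shows that $\psi\subset\Pi$.

Apply Lemma \ref{embed} to the Pfister forms in the conditions $(C_j)$ for $\phi_a$, with $j<r$
as in (ii). They are anisotropic over $E$, since $2^f-k>s_j$. If stage $a$ is partial,
include a subform $\theta\subset\psi$ of dimension $(k+m_a)/2$. By \eqref{ineq}, this
dimension is at most $\min(k,2^{r-1})$. With new variables $t_j$, put
$$\alpha=c\tau\pf{t_{r+1},\dots,t_a},\qquad\rho=\alpha-\Pi,\qquad q_r=\rho+\psi=\phi_a+\alpha.$$

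Condition (i) is clear. In (ii), either $j<r$ or $f\le j<a$. In the first case, the Pfister
form of $(C_j)$ divides $\tau$. In the second, $2^f-k\le s_j$, and any $j$-fold factor of
$\alpha$ will do.

In (iii), $f-1$ is one of the prescribed indices, by (B1). At that index use the mutation
given by $\psi,\pi,c,x$, and use trivial mutations at the others. The result is
$x\psi+\alpha$, which is congruent to $x(\psi-c\alpha)$ modulo $I^{a+1}$. Both $\psi$ and $c\alpha$
contain $\theta$. So $\psi-c\alpha$ has anisotropic dimension at most $2^a+k-2\dim\theta=s_a$.
Thus $q_r$ is a solution.

The Witt index $w$ of $\alpha\perp-\Pi$ equals that of $c\tau\perp-\Pi$. It is positive, since
both forms represent $c$. It is less than $2^r$, since $\Pi$ stays anisotropic over $E'(\tau)$.
So $\rho$ has the level $2^a+2^f-2w\in(2^a,2^{a+1})$, which is not divisible by $2^{r+1}$.
As $\rho\equiv-\Pi$ modulo $I^a$, we have $k^a_j(\rho)=0$ for $j<f$, by Lemma \ref{twist}
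(for $a=2$, by the discriminant). Hence (A1) and (A2) give $r\in R_a(\rho)$.
Therefore the conclusion of Lemma \ref{compare} holds for $q_r$, and so also for $\phi$.

\medskip\noindent{\bf The splitting pattern of $\phi$.}
At heights $<a$, the forms $\phi$ and $\phi_a$ have the same walls. One inclusion comes from
Lemma \ref{twist}, the other from specialization. Specialization also gives
$s_a(\phi)\ge s_a$ and $2^{a+1}\in\SP(\phi)$.

If $R_a=\emptyset$, the walls agree at height $a$ as well (for $a=1$, compare discriminants).
So $s_a(\phi)=s_a$ and $R_a(\phi)=\emptyset$.

Let $R_a\ne\emptyset$. Then $s_a(\phi)=s_a$. This is trivial if $m_a=0$, and otherwise follows
from (iii), Lemma \ref{twist} and Proposition \ref{mutate}.

For simple $r\in R_a$, Lemma \ref{compare} translates the wall $s_a$ to a wall $s_a-2^r$.
Since $\|s_a-2^r\|_r>k^a_r$, we get $r\in R_a(\phi)$. If $r\in R_a$ is not simple, then $R_r$ is a
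non-empty set of simple indices. It lies in $R_a$ by (A3), and (A3) for $\phi$ gives
$r\in R_a(\phi)$.

Conversely, suppose $j\in R_a(\phi)\setminus R_a$. Then $k^a_j<2^j$, so $j$ is as in (ii), by (B2).
Put $s=2^{a+1}-2^j+m_a$. For $r<j$ we have $\|s\|_r=\|s_a\|_r\le k^a_r$. For $r\ge j$ we have
$\|s\|_r\le k^{a+1}_r(\phi)$, and $N^a_r\le s$ if $r\in R_a(\phi)$. So $s\in\SP(\phi)$ by (A2). But
$\|s\|_j>s_j$, contradicting $(C_j)$.

Thus $R_a(\phi)=R_a$. By (A2), $\SP(\phi)$ agrees with $S$ up to $s_{a+1}$. We take for
$\phi_{a+1}$ the anisotropic part of $\phi$ at this level. For large $a$, we get
$\SP(\phi_a)=S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity follows from Theorem \ref{nec} and the Arason--Pfister theorem. For the converse,
note that the form constructed above lies in $I^n$ when $n\ge2$ and $s_{n-1}=0$.
We examine the conditions (B1) and (B2).

Let $\max S\le2^{n+4}$, and let $r$ be released at the first partial stage $a$.
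By \eqref{ineq}, $0<s_r<2^r$, so $r\ge n+1$. Suppose $a=n+2$. Then $r=n+1$ and
$s_r=2^{n+1}-2^j$, by Example \ref{holes}. No index $<j$ is released at stage $n$, by (A1), or
at stage $n+1$, by \eqref{ineq}. So $2^j$ divides $m_a$, whereas $0<m_a<2^j$.
Thus $a=n+3$. Then (B1) and (B2) hold, and Theorem \ref{suf} applies.

Now let $\max S\le64$ and $n=1$. By \eqref{ineq}, an index released at a partial stage is at
least $3$. If stage $4$ is not partial, (B1) and (B2) hold. If it is partial, then
$R_4=\{3\}$, $m_4=2$, and stage $5$ is not partial. The conditions fail only if $R_5=\{2\}$,
which forces $s_1=s_2=s_3=2$. It remains to realize the set
\begin{equation}\label{last}
\{0,2,14,18,22,26,30\}\cup\big((2\Z\cap[32,64])\setminus\{40,48,56\}\big),
\end{equation}
of which $S$ is an initial segment.

The preceding proof gives a form $\rho_0\in I^3$ with splitting pattern $\{0,8,12,16,18\}$ and
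$\rho_0\in\pf dI+I^4$. Here $d$ is not a square, because $\rho_0\notin I^4$. Over $F(\sqrt d)$,
the form $\rho_0$ lies in $I^4$. It is not hyperbolic there, for otherwise its discriminant
would be $d$. So its anisotropic dimension there is $16$. Hence
$\rho_0\simeq\eta_0\perp c\pf d$. With a variable $t$, put
$$\rho=\pf t\rho_0,\qquad\eta=\pf t\eta_0,\qquad q=\eta\perp c\pf d.$$
The form $q$ has dimension $34$, and differs from each of $\rho$ and $\eta$ by a binary form.

Modulo $I^5$, the forms $\rho$ and $\eta$ are multiples of $\pf{d,t}$, with factors of even and
of odd dimension respectively. By the Arason--Pfister theorem, their anisotropic parts of
dimension $<32$ are divisible by $\pf{d,t}$. So the levels of $\rho$ below $32$ are $0,16,24$,
and those of $\eta$ lie in $\{0,4,12,20,28\}$. Also $36\in\SP(\rho)$, so $2\in R_5(\rho)$.

It follows that $q$ has no level in $(2,14)$, and that $16\notin\SP(q)$. It has the level $2$,
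one of the levels $14,18$, and one of the levels $22,26$. Over $F(\sqrt d)(t)$ it has the level
$32$. By Theorem \ref{nec}, $\SP(q)$ agrees with \eqref{last} up to $34$.

Add to $q$ a generic $6$-fold Pfister form $\sigma$. This produces the level $64$ and does not
change the walls at heights $\le5$. Lemma \ref{compare} gives $2\in R_5(q+\sigma)$.
On the other hand, $k^5_3(\eta)=4$ and $R_5(\eta+\sigma)=\emptyset$. So $\eta+\sigma$ has no level in
$(36,44)$, and $40\notin\SP(q+\sigma)$. By Theorem \ref{nec}, $R_5(q+\sigma)=\{2\}$.
The form at level $64$ therefore realizes \eqref{last}.
\end{proof}

\end{document}
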